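\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amscd}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defini}[teo]{Definition}
\newtheorem{con}[teo]{Condition}

\newcommand{\Sh}{{\rm Sh}}
\newcommand{\Th}{{\rm Th}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\MT}{{\rm MT}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\der}{{\rm der}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\ab}{{\rm ab}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\AAA}{{\mathbb A}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\bM}{{\bf M}}

\newenvironment{prf}[1]{\trivlist\item[\hskip\labelsep{\bf #1.}]}{~\hspace{\fill}~$\square$\endtrivlist}
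\newenvironment{proof}{\begin{prf}{Proof}}{\end{prf}}

\title{Categoricity of covers in all dimensions\\ and the Mumford--Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every Galois covering of a quasi-projective complex variety, of any dimension, is described by an $\cL_{\omega_1,\omega}$-sentence with exactly one model in each infinite cardinality. For an arbitrary Shimura variety, we show that a model of the natural axioms is determined by its algebraic points and its transcendence degree. We deduce that a Shimura variety of abelian type is categorical if and only if the Mumford--Tate conjecture holds for the abelian varieties it parametrises. In particular, Hilbert modular varieties, ball quotients and orthogonal Shimura varieties over $\QQ$ are categorical.
\end{abstract}

\section{Introduction}

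Let $(G,X)$ be a Shimura datum with $G$ adjoint, let $X^+$ be a connected component of $X$ and let $K\subset G(\AAA_f)$ be a neat compact open subgroup. Put $\Gamma:=G(\QQ)^+\cap K$. The quotient $\Gamma\backslash X^+$ is the set of complex points of a variety $S$, which we call a {\it Shimura variety}. It lies at the foot of a tower $\pi:\hat S\rightarrow S$ of congruence covers, on which $G(\QQ)^+$ acts, and the uniformisation $p:X^+\rightarrow S(\CC)$ lifts to an equivariant map
\begin{align*}
\iota:X^+\rightarrow\hat S(\CC).
\end{align*}
We write $k_0\subset\Qb$ for the field of definition of all the special points of the tower.

Zilber's programme asks whether such a transcendental map can be recognised from its algebraic properties alone. Consider an equivariant map of sets $q:X^+\rightarrow\hat S(\CC)$. We call $q$ {\it admissible} if it satisfies two conditions. The {\it standard fibres} condition says that the fibres of $\pi\circ q$ are the $\Gamma$-orbits. The {\it special subvarieties} condition says that $q$ sends every special domain $Y\subset(X^+)^m$ into the tower over $Y$, and that $\pi(q(Y))=p(Y)$ (see Section \ref{special}). We call $q$ {\it standard} if there is a commutative diagram
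\begin{center}
$\begin{CD}
X^+ @>\psi>> X^+\\
@VV\iota V @VVq V\\
\hat S(\CC) @>\sigma>> \hat S(\CC),
\end{CD}$
\end{center}
in which $\psi$ is an equivariant bijection preserving each special domain and $\sigma$ is an automorphism of $\CC$ over $k_0$. For modular curves and for Shimura curves over $\QQ$, Daw and Harris \cite{DH} proved that the corresponding axioms characterise the uniformisation in this way. We prove the following in all dimensions:

\begin{teo}\label{main}
Let $S$ be any Shimura variety.
\begin{enumerate}
\item[(1)] An admissible map that agrees with $\iota$ on $p^{-1}(S(\Qb))$ is standard.
\item[(2)] Every admissible map is standard if and only if the open image Condition \ref{OI} holds for the algebraic points of the powers of $S$.
\item[(3)] If $S$ is of abelian type, this happens if and only if the Mumford--Tate conjecture is true for the abelian varieties attached to the points of $S(\Qb)$.
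\end{enumerate}
\end{teo}

In the language of model theory, the two conditions, together with infinite transcendence degree, form an $\cL_{\omega_1,\omega}$-sentence $\Phi_S$. Theorem \ref{equiv} states that $\Phi_S$ has either exactly one model in every infinite cardinality, or at least $2^{\aleph_0}$ models in every infinite cardinality. In the first case, which is the case of (2), we say that $S$ is {\it categorical}.

\begin{cor}\label{families}
The Mumford--Tate conjecture for abelian varieties over number fields is equivalent to the categoricity of all Siegel modular varieties. Unconditionally, $S$ is categorical whenever $(G,X)$ is a product of data of the following kinds:
\begin{enumerate}
\item[(a)] $G$ is of type $A_1$, as for Hilbert modular varieties and for Shimura curves over any totally real field;
\item[(b)] $X^+$ is a complex ball;
\item[(c)] $G$ is the adjoint group of a rational quadratic form of signature $(2,n)$, as for the moduli spaces of polarised K3 surfaces.
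\end{enumerate}
\end{cor}

We do not prove the Mumford--Tate conjecture, and so we do not decide whether every Shimura variety is categorical. Theorem \ref{main} shows that nothing else stands in the way in abelian type, and that the conjecture cannot be avoided.

The geometric half of the argument is not special to Shimura varieties. Let $k\subset\CC$ be a countable algebraically closed field, let $T$ be a quasi-projective variety over $k$ and let $p:U\rightarrow T(\CC)$ be a Galois covering with countable group. Name the analytic components, or {\it branches}, of the preimages of the $k$-subvarieties of the powers of $T$ and of the affine line. Let $\Th^\infty_{\sf SB}({\bf p})$ be the first order theory of the resulting structure, together with infinite transcendence degree and the axiom that every point over a subvariety lies on one of its branches.

\begin{teo}\label{covers}
The theory $\Th^\infty_{\sf SB}({\bf p})$ has exactly one model, up to isomorphism, in every infinite cardinality.
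\end{teo}

We assume neither that $T$ is smooth nor that the covering group is residually finite. The points of $U$ over $T(k)$ are branches, and so they are named. This is why no arithmetic intervenes.

{\it The main difficulty in higher dimensions is to control the fields generated by independent systems of algebraically closed fields.} We do this with an elementary statement about loops in $\CC^n$, Lemma \ref{loops}. Its combinatorial core is Moore's proof that simplicial groups are Kan complexes (see \cite{May}, Theorem 17.1).

The subject begins with the covers of the multiplicative group (see \cite{Z1} and \cite{BZ}), and branches were used as relations by Gavrilovich \cite{Ga}. Commutative groups were treated by Bays, Hart and Pillay \cite{BHP}, and non-arithmetic Fuchsian groups by Baldwin and Nagloo \cite{BN}. Two papers are closest to ours. Zilber \cite{Z2} attached a related class of structures to the covers of smooth varieties. He proved categoricity in $\aleph_1$ in general, but in all uncountable cardinals only in dimension one. Eterovi\'c \cite{E} introduced the special subvarieties condition, characterised categoricity by two finite index conditions, and verified them for the Siegel varieties of genus $2$ and $3$. Our Proposition \ref{crown} is an unconditional substitute for his second condition. The necessity of an open image condition is due to \cite{DH} and \cite{E}; we give a direct proof that avoids Keisler's theorem. The idea of specialising an independent system into its faces occurs in \cite{BZ}, \cite{BHP} and \cite{BHHKK}, and we assemble isomorphisms as in \cite{K}. An extension of \cite{BHHKK} to almost quasiminimal classes is discussed in \cite{BV}. We use no general theorem on excellence.

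\section{Shimura varieties}

Our reference for Shimura varieties is \cite{M}. Maps are applied to tuples coordinatewise, and a {\it translate} of an $m$-tuple is its image under an element of $(G(\QQ)^+)^m$.

Since $G$ is adjoint, the inverse limit of the Shimura varieties of $(G,X)$ has complex points
\begin{align*}
\Sh(\CC)=G(\QQ)\backslash(X\times G(\AAA_f)).
\end{align*}
Both $\Sh$ and the right action of $G(\AAA_f)$ are defined over the reflex field $E$, and $K$ acts freely. For $K'\subset K$ open, let $S_{K'}$ be the image of $X^+\times\{1\}$ in $\Sh/K'$. Then $S=S_K$, $\hat S=\varprojlim S_{K'}$ and $\iota(x)=[x,1]$. An element $g\in G(\QQ)^+$ acts by $g\cdot[x,a]=[x,ag^{-1}]$. The field $k_0$ is generated over $E^{\ab}$ by the fields of definition of the special points of all the $S_{K'}$.

\subsection{Mumford--Tate groups}

Consider the Tannaka group of the category of polarisable rational Hodge structures, with its forgetful fibre functor. The simply connected cover of its derived group is a product
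\begin{align*}
\cM=\prod_\alpha M_\alpha
\end{align*}
of simply connected, $\QQ$-almost simple groups. For a set $B$ of indices, we write $\cM_B$ for the corresponding subproduct. A tuple $\bar x\in(X^+)^m$ puts a Hodge structure on each representation of $G^m$. It therefore defines a homomorphism
\begin{align*}
\varphi_{\bar x}=(\varphi_{x_1},\ldots,\varphi_{x_m}):\cM\rightarrow G^m
\end{align*}
with image $\MT(\bar x)^{\der}$. We have $\varphi_{g\bar x}=g\varphi_{\bar x}g^{-1}$ for rational $g$. The {\it support} $\supp(\bar x)$ is the finite set of $\alpha$ on which $\varphi_{\bar x}$ is non-trivial. For such $\alpha$, the group $M_\alpha(\RR)$ is connected and not compact. Hence $M_\alpha(\QQ)$ is dense in $M_\alpha(\AAA_f)$, by strong approximation (see \cite{PR}, Theorem 7.12).

For $\xi\in\cM(\AAA_f)$, we define the {\it twisted uniformisation}
\begin{align*}
\iota_\xi(x):=[x,\varphi_x(\xi)].
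\end{align*}
It is $G(\QQ)^+$-equivariant. Furthermore,
\begin{align}\label{rational}
\iota_{\xi\eta}(\bar x)=\varphi_{\bar x}(\eta)^{-1}\cdot\iota_\xi(\bar x)
\end{align}
whenever $\varphi_{\bar x}(\eta)$ is rational. This makes sense because of the following lemma:

\begin{lem}\label{positive}
If $\eta\in\cM(\AAA_f)$ and $h:=\varphi_{\bar x}(\eta)$ is rational, then $h\in\varphi_{\bar x}(\cM(\RR))$. In particular, $h\in(G(\QQ)^+)^m$.
\end{lem}

\begin{proof}
The fibre of $\cM_{\supp(\bar x)}$ over $h$ is a finite \'etale $\QQ$-scheme with a point over every $\QQ_\ell$. By Chebotarev's theorem, every element of $\Gal(\Qb/\QQ)$ fixes one of its geometric points. Apply this to complex conjugation.
\end{proof}

\subsection{Special domains}\label{special}

A {\it special domain} is a set of the form $Y_{\bar x}:=\varphi_{\bar x}(\cM(\RR))\bar x$. It is a product of hermitian symmetric domains $Y_\alpha$, indexed by $\alpha\in\supp(\bar x)$, and $Y_\alpha$ depends only on $\alpha$. If $\bar y\in Y_{\bar x}$, then $\MT(\bar y)\subset\MT(\bar x)$. Hence
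\begin{align}\label{smaller}
Y_{\bar y}\subset Y_{\bar x}\quad\text{and}\quad\varphi_{\bar y}(\cM(\AAA_f))\subset\varphi_{\bar x}(\cM(\AAA_f)).
\end{align}

There are countably many special domains $Y$. The image of $Y$ in $S_{K'}^m$ is a special subvariety. It is defined over $k_0$, since its special points are Zariski dense. We write $Z_Y$ for the image in $S^m$, and $\hat Y\subset\hat S^m$ for the inverse limit of all the images. The special subvarieties condition reads
\begin{align*}
q(Y)\subset\hat Y(\CC),\qquad\pi(q(Y))=Z_Y(\CC).
\end{align*}

\begin{lem}\label{tower}
Let $Y=Y_{\bar x}$.
\begin{enumerate}
\item[(1)] $\hat Y(\CC)$ consists of the points $[\bar y,\varphi_{\bar x}(\xi)]$ with $\bar y\in Y$ and $\xi\in\cM(\AAA_f)$. The image of such a point in $S^m$ is the image of a translate of $\bar y$.
\item[(2)] For any $\bar y$ and $\xi$, we have $\iota_\xi(\bar y)\in\hat Y$ if and only if $\bar y\in Y$.
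\item[(3)] If $\bar d\in\hat Y(\CC)$ and $\pi(\bar d)$ lies in no special subvariety of dimension less than $\dim Y$, then $\bar d=\iota_\xi(\bar y)$ for some $\xi$ and some $\bar y$ with $Y_{\bar y}=Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\varphi=\varphi_{\bar x}$. Given $K'$, strong approximation provides a rational $\mu$ with $\varphi(\mu^{-1}\xi)\in K'^m$. Then $[\bar y,\varphi(\xi)]$ and $\iota(\varphi(\mu)^{-1}\bar y)$ have the same image in $S^m_{K'}$. This gives one inclusion in (1), and the second assertion.

Conversely, let $\bar d\in\hat Y(\CC)$ and let $V\subset\cM_{\supp(\bar x)}(\AAA_f)$ be a compact open subgroup with $\varphi(V)\subset K^m$. The points of $Y$ over $\pi(\bar d)$ form finitely many orbits under the rational points of $V$, with representatives $\bar y_i$ say. Their images under $\iota$ lie in the compact set $\bigcup_i[\bar y_i,\varphi(V)]$. Since $\bar d$ is a limit of such images, it lies in this set too.

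In (2), one direction follows from (1) and (\ref{smaller}). For the other, suppose that $\iota_\xi(\bar y)=[\bar y',\varphi(\eta)]$ with $\bar y'\in Y$. Then there is a rational $g$ such that $\bar y'=g\bar y$ and
\begin{align*}
\varphi(\eta)=g\varphi_{\bar y}(\xi)=\varphi_{\bar y'}(\xi)g.
\end{align*}
Hence $g\in\varphi(\cM(\AAA_f))$, by (\ref{smaller}). By Lemma \ref{positive}, $g$ preserves $Y$, and so $\bar y\in Y$.

For (3), write $\bar d=[\bar y,\varphi(\eta)]$. By (1) and the hypothesis, $\dim Y_{\bar y}=\dim Y$. Hence $Y_{\bar y}=Y$, and (\ref{smaller}) applies with $\bar x$ and $\bar y$ exchanged.
\end{proof}

For an algebraically closed field $F\subset\CC$, let $\cA(F)$ be the union of the supports of the points $x$ with $p(x)\in S(F)$.

\begin{lem}\label{supports}
\begin{enumerate}
\item[(1)] If $\supp(y)\subset\supp(\bar x)$, then $p(y)$ is algebraic over the field generated by the coordinates of $p(\bar x)$.
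\item[(2)] If $\alpha\in\supp(x)$, there is a point $y$ with support $\{\alpha\}$ such that $\varphi_y=\varphi_x$ on $M_\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the projection $Y_{(\bar x,y)}\rightarrow Y_{\bar x}$ is bijective. The corresponding morphism of special subvarieties is defined over $\Qb$ and has countable, hence finite, fibres. In (2), choose $y\in Y_x$ with the same component as $x$ in $Y_\alpha$ and with special components in the other factors.
\end{proof}

Different points may detect different parts of the centre of $M_\alpha$, and we must keep track of this. For $\alpha\in\cA(\CC)$, let $C_\alpha$ be the intersection of the kernels of all the $\varphi_x$ on $M_\alpha$. By Lemma \ref{supports} (2), some finite set of points with support $\{\alpha\}$ already cuts out $C_\alpha$. We call such a set a {\it frame} for $\alpha$. By Lemma \ref{supports} (1), if $\alpha\in\cA(F)$, then every frame for $\alpha$ lies over $S(F)$.

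A tuple $\bar x$ is {\it saturated} if it contains a frame for each element of $A:=\supp(\bar x)$. The kernel of $\varphi_{\bar x}$ on $\cM_A$ is then $\prod_{\alpha\in A}C_\alpha$. Therefore, for every $\bar y$,
\begin{align}\label{factor}
\varphi_{\bar y}|_{\cM_A}\text{ is the composite of }\varphi_{\bar x}\text{ with a homomorphism over }\QQ.
\end{align}
Supports, frames and saturation are invariant under translation. We may therefore speak of them for points of $S(\CC)$ and of $\hat S(\CC)$.

\subsection{Galois representations}

Suppose that $p(\bar x)$ is defined over a number field $L\supset E$. The formula $\sigma\iota(\bar x)=[\bar x,r_{\bar x}(\sigma)]$ defines a continuous homomorphism
\begin{align*}
r_{\bar x}:\Gal(\Qb/L)\rightarrow K^m.
\end{align*}

\begin{con}\label{OI}
For every tuple $\bar x$ with $p(\bar x)$ algebraic, the image of $r_{\bar x}$ contains $\varphi_{\bar x}(V)$ for some open subgroup $V$ of $\cM_{\supp(\bar x)}(\AAA_f)$.
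\end{con}

\begin{lem}\label{constants}
If Condition \ref{OI} holds, it also holds for the restrictions of the $r_{\bar x}$ to $\Gal(\Qb/k_0L)$.
\end{lem}

\begin{proof}
Each special point is defined over an abelian extension of its reflex field, and the degrees of these reflex fields are bounded in terms of $G$. Hence there is an $N\geq1$ such that every commutator $[\sigma^N,\tau^N]$ is trivial on $k_0$. It suffices to show that the $[a^N,b^N]$, for $a,b\in V$, topologically generate an open subgroup.

We may assume that $V=\prod_\ell V_\ell$ is compact. At each $\ell$, we obtain an open subgroup of $V_\ell$, because the Lie algebra is semisimple. For large $\ell$, the group $V_\ell$ is perfect and is generated by its pro-$\ell$ subgroups, so we obtain all of $V_\ell$.
\end{proof}

For transcendental points we use two theorems. By Andr\'e (\cite{A}, Theorem 1), the connected algebraic monodromy group of a polarisable integral variation of Hodge structure on a smooth variety is a normal subgroup of the derived generic Mumford--Tate group. By Nori (\cite{N}, Theorem 5.4), a finitely generated, Zariski dense subgroup of an arithmetic group in a simply connected semisimple $\QQ$-group has open closure in the finite adelic points. Their combination is well known (compare \cite{B}).

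\begin{lem}\label{monodromy}
Let $W$ be a smooth irreducible variety over $\Qb$ with a morphism to $S^m$, and let $w\in W(\CC)$ be a $\Qb$-generic point with image $p(\bar z)$. Let $H\subset\Gamma^m$ be the monodromy group, at $(w,\bar z)$, of the pull-back of $(X^+)^m$. Then the closure of $H$ in $K^m$ contains $\varphi_{\bar z}(V)$ for an open subgroup $V$ of $\cM_B(\AAA_f)$, where $B=\supp(\bar z)\setminus\cA(\Qb)$.
\end{lem}

\begin{proof}
Special subvarieties are defined over $\Qb$. Hence the component of the pull-back through $(w,\bar z)$ maps into $Y_{\bar z}$, and the generic Mumford--Tate group is $\MT(\bar z)$. By Andr\'e's theorem, the connected algebraic monodromy group is $\varphi_{\bar z}(\cM_{B'})$ for some $B'\subset\supp(\bar z)$.

If $\alpha\in\supp(\bar z)\setminus B'$, the variation on the Lie algebra of $M_\alpha$ has finite monodromy. By the theorem of the fixed part, it is constant on a finite cover. Evaluating it at an algebraic point of $W$, we find that $\alpha\in\cA(\Qb)$. Thus $B\subset B'$. Finally, a subgroup of finite index in $H$ lifts to an arithmetic subgroup of $\cM_{B'}$, and Nori's theorem applies to the lift.
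\end{proof}

\section{Model theory}

\subsection{Axiomatisation for Shimura varieties}

\begin{defini}
A {\rm Shimura structure} is a pair $(F,D)$, where $F\supset k_0$ is an algebraically closed field and $D\subset\hat S(F)$ is stable under $G(\QQ)^+$, such that
\begin{enumerate}
\item[$({\sf SF})$] $D$ meets each fibre of $\pi$ in exactly one $\Gamma$-orbit;
\item[$({\sf SS})$] $\pi(D^m\cap\hat Y(F))=Z_Y(F)$ for every special domain $Y\subset(X^+)^m$.
\end{enumerate}
\end{defini}

We regard $(F,D)$ as a two-sorted structure, with constants for $k_0$, the action of $G(\QQ)^+$ and the maps $D\rightarrow S_{K'}(F)$. An isomorphism is then an isomorphism of fields over $k_0$ that carries one set $D$ to the other. The axioms, together with infinite transcendence degree, form the $\cL_{\omega_1,\omega}$-sentence $\Phi_S$.

Shimura structures restrict to algebraically closed subfields containing $k_0$, and they are closed under unions of chains. After embedding $\Qb$ in $F$ over $k_0$, we call $D\cap\hat S(\Qb)$ the {\it algebraic part}. It is countable.

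\begin{lem}\label{normal}
Let $(F,D)$ be a Shimura structure with $F\subset\CC$. Every tuple $\bar d$ in $D$ has the form $\iota_\xi(\bar x)$, where $\pi(\bar d)$ is the image of a translate of $\bar x$.
\end{lem}

\begin{proof}
Choose $Y$ of least dimension with $\pi(\bar d)\in Z_Y$. By $({\sf SS})$ and $({\sf SF})$, we may replace $Y$ by a $\Gamma^m$-translate so that $\bar d\in\hat Y$. Now apply Lemma \ref{tower}.
\end{proof}

\begin{lem}\label{maps}
An admissible map $q$ is injective, $(\CC,q(X^+))$ is a Shimura structure, and $q^{-1}(\hat Y)=Y$ for all $Y$. Hence $q$ is standard if and only if this structure is isomorphic to $(\CC,\iota(X^+))$.
\end{lem}

\begin{proof}
Injectivity follows from the standard fibres condition, because $\Gamma$ acts freely on $\hat S$. The second assertion is clear.

Suppose that $q(\bar x)\in\hat Y$. If $\pi q(\bar x)\in Z_{Y'}$, then $\bar x$ lies in a $\Gamma^m$-translate of $Y'$, and so $\dim Y'\geq\dim Y_{\bar x}$. By Lemma \ref{tower} (3), $q(\bar x)=\iota_\xi(\bar y)$ with $Y_{\bar y}=Y_{\bar x}$. By Lemma \ref{tower} (2), $\bar y\in Y$, and hence $\bar x\in Y$. Finally, given an isomorphism $\sigma$, put $\psi=q^{-1}\sigma\iota$.
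\end{proof}

\subsection{Axiomatisation for arbitrary covers}

Let $k$ and $p:U\rightarrow T(\CC)$ be as in the introduction. Whenever we discuss this setting, $\Gamma$ denotes the covering group. We extend $p$ by the identity on field coordinates to maps $U^m\times\CC^r\rightarrow(T^m\times\AAA^r)(\CC)$.

If $V\subset T^m\times\AAA^r$ is an irreducible closed $k$-subvariety, a {\it branch} over $V$ is the closure of a connected component of $p^{-1}(V^{\rm sm}(\CC))$. There are countably many branches. The structure $\bf p$ has sorts $U$ and $\CC$. Its language consists of the ring operations, constants for $k$, the elements of $\Gamma$, a symbol $q$ for the covering map and a relation for each branch. The {\it standard branches} condition is the scheme
\begin{align*}
{\sf SB}_V:=\forall\bar x\Big(q(\bar x)\in V\rightarrow\bigvee_{B\text{ over }V}B(\bar x)\Big).
\end{align*}

The {\it locus} of a tuple is the Zariski closure over $k$ of its image. A tuple of $\bf p$ lies on exactly one branch over its locus, which we call {\it its branch}. From now on, {\it type} means quantifier-free type, and $\equiv$ denotes equality of types.

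\begin{lem}\label{types}
Given $V$ and an atomic formula, there is a dense open $k$-subvariety $V^\circ\subset V^{\rm sm}$ such that the formula defines an open and closed subset of $p^{-1}(V^\circ(\CC))$. Hence two tuples of $\bf p$ have the same type if and only if they have the same branch.
\end{lem}

\begin{proof}
This is clear for polynomial equations and for equations $\gamma x=\gamma'y$. Consider a branch $B'$ over $V'$, applied to a tuple of terms. The terms induce a rational map from $V$ to the ambient variety of $V'$. If its image is not contained in $V'$, the formula is false over a dense open set.

Otherwise, let $\tilde V'$ be the normalisation of $V'$. Then $B'$ is the image of a connected component of the covering pulled back to $\tilde V'$. For small $V^\circ$, the reduced fibre product $V^\circ\times_{V'}\tilde V'$ is finite \'etale over $V^\circ$. Our set is therefore the image of an open and closed set under a finite covering map.

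The last assertion follows, since the part of a branch lying over $V^\circ$ is connected.
\end{proof}

Let $\cK$ be the class of structures in which the field $F\supset k$ is algebraically closed, $q$ maps onto $T(F)$ with the $\Gamma$-orbits as fibres, and every tuple has the type of a tuple of $\bf p$. Every model of $\Th({\bf p})$ and $\sf SB$ belongs to $\cK$. Indeed, the conclusions of Lemma \ref{types} are first order statements about individual branches, and $\sf SB$ for the components of the diagonal gives the condition on fibres. The class $\cK$ is closed under unions of chains and under restriction to algebraically closed subfields containing $k$.

\begin{lem}\label{step}
Let $\bM,\bM'\in\cK$, and let $\bar a\in\bM$ and $\bar a'\in\bM'$ have the same type. If $b\in\bM$ and $q(b)$ is algebraic over $k(q(\bar a))$, there is $b'\in\bM'$ with $(\bar a,b)\equiv(\bar a',b')$.
\end{lem}

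\begin{proof}
Let $B$ and $C$ be the branches of $\bar a$ and $(\bar a,b)$, lying over $V$ and $W$. The map $W\rightarrow V$ is finite \'etale over a dense open set. Over this set $C\rightarrow B$ is a covering map, and so it is surjective.

Choose $b'_1,\ldots,b'_r\in\bM'$ above the points of $W$ that lie over $q(\bar a')$. The tuple $(\bar a',b'_1,\ldots,b'_r)$ has the type of some tuple $(\bar u,v_1,\ldots,v_r)$ of $\bf p$. There is a $v$ with $(\bar u,v)\in C$, and necessarily $v=\gamma v_j$ for some $\gamma$ and $j$. Put $b'=\gamma b'_j$. If $b$ is a field element, the argument is the same with $\gamma$ omitted.
\end{proof}

If a tuple has branch $B$, adjoining a transcendental field element gives a tuple with branch $B\times\CC$. By back-and-forth, it follows that the members of $\cK$ of infinite transcendence degree are exactly the models of $\Th^\infty_{\sf SB}({\bf p})$.

\section{Categoricity}

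\subsection{Loops}\label{cubes}

Fix $t=(t_1,\ldots,t_n)\in\CC^n$ with coordinates algebraically independent over $k$. Let $F\subset\CC$ be the algebraic closure of $k(t)$, and let $\bM$ be the restriction of $\bf p$ to $F$. Omitting $t_j$, we obtain the {\it faces} $F^j$ and $\bM^j$. We write $\pr_j:\CC^n\rightarrow\CC^{n-1}$ for the map that forgets the $j$-th coordinate. Hypersurfaces are defined over $k$, so they do not contain $t$. Paths are composed from left to right.

Let $\bar b$ be a tuple in $\bM$. A hypersurface $\Delta\subset\CC^n$ is {\it adapted} to $\bar b$ if the locus of $(t,\bar b)$ is finite \'etale over the complement of $\Delta$. Adapted hypersurfaces exist and may be enlarged freely. A hypersurface adapted to each coordinate is adapted to the tuple.

The part of the branch of $(t,\bar b)$ lying over $\CC^n\setminus\Delta$ is a connected covering space $\mathcal E$. A loop at $t$ that avoids $\Delta$ therefore carries $\bar b$ to another tuple of $\bM$, and it acts coordinate by coordinate. By Lemma \ref{types},
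\begin{align}\label{criterion}
(t,\bar b)\equiv(t,\bar b')\iff\text{some loop avoiding $\Delta$ carries $\bar b$ to $\bar b'$}.
\end{align}
An element of $\bM^j$ has an adapted hypersurface of the form $\pr_j^{-1}(\Delta_j)$. The effect of a loop $\lambda$ on this element depends only on the homotopy class of $\pr_j\lambda$ in the complement of $\Delta_j$.

Given $\Delta$, choose an open polydisc $P\ni t$ disjoint from $\Delta$, and a point $c\in P\cap k^n$. For $a\subset\{1,\ldots,n\}$ and $y\in\CC^n$, let $y^a$ be the point obtained by replacing $y_j$ with $c_j$ for each $j\in a$. We use the same notation for paths.

\begin{lem}\label{loops}
Let $\mathcal E\rightarrow\CC^n\setminus\Delta$ be any covering, with a section $\beta$ over $P$, and let $J\subset\{1,\ldots,n\}$. Let $\lambda$ be a loop at $t$ such that $\lambda^a$ avoids $\Delta$ for all $a\subset J$. Suppose that, for non-empty $a\subset J$, the lift of $\lambda^a$ starting at $\beta(t^a)$ is closed.

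Then, for any hypersurfaces $\Delta_j\subset\CC^{n-1}$, indexed by $j\in J$, there is a loop $\lambda'$ at $t$, avoiding $\Delta$, such that
\begin{enumerate}
\item[(1)] the lifts of $\lambda$ and $\lambda'$ starting at $\beta(t)$ have the same end point;
\item[(2)] each $\pr_j\lambda'$ avoids $\Delta_j$ and is null-homotopic in its complement.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Omega$ be the complement of $\Delta$ and the $\pr_j^{-1}(\Delta_j)$. Choose $t'\in P\cap\Omega$ with $t'_j$ very close to $c_j$ for all $j\in J$. Choose a path $\kappa$ in $P\cap\Omega$ from $t$ to $t'$, and put $\mu=\kappa^{-1}\lambda\kappa$. For $a\subset J$, let $y^{(a)}$ be the result of replacing $y_j$ with $t'_j$ for each $j\in a$.

The path $\kappa^{(a)}$ lies in $P$. For non-empty $a$, the loop $\lambda^{(a)}$ is uniformly close to $\lambda^a$. Hence all the $\mu^{(a)}$ are loops at $t'$ avoiding $\Delta$ and, for non-empty $a$, the lift of $\mu^{(a)}$ starting at $\beta(t')$ is closed. The set
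\begin{align*}
\{y:y^{(a)}\in\Omega\text{ for all }a\subset J\}
\end{align*}
is Zariski open and contains $t'$. After a small homotopy of $\mu$, which does not affect the lifts, we may therefore assume that every $\mu^{(a)}$ lies in $\Omega$.

Let $\mathcal F$ be the free group on symbols $x_a$, for $a\subset J$, and define
\begin{align*}
e:\mathcal F\rightarrow\pi_1(\Omega,t'),\qquad e(x_a)=\mu^{(a)}.
\end{align*}
For $j\in J$, let $\delta_j$ be the endomorphism $x_a\mapsto x_{a\cup\{j\}}$ of $\mathcal F$. The $\delta_j$ are commuting idempotents, and $\pr_{j*}\circ e=\pr_{j*}\circ e\circ\delta_j$. Enumerate $J$ as $j_1,\ldots,j_s$ and put
\begin{align*}
w_0=x_\emptyset,\qquad w_i=\delta_{j_i}(w_{i-1})^{-1}w_{i-1}.
\end{align*}
By induction, $\delta_{j_h}(w_i)=1$ for all $h\leq i$. Hence every $\pr_{j*}e(w_s)$ is trivial. Moreover, $w_s$ is a word in the $x_a$ with $a\neq\emptyset$, followed by $x_\emptyset$. Hence $e(w_s)$ moves $\beta(t')$ as $\mu$ does. We take $\lambda'=\kappa\,e(w_s)\,\kappa^{-1}$.
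\end{proof}

Now let $\mathcal E$ be the covering attached to $\bar b$, and let $\beta$ be its section through $\bar b$. For non-empty $a$, we regard the {\it specialisation} $\beta(t^a)$ as a tuple of $\bM$. It lies in $\bM^j$ for every $j\in a$. The hypersurface $\{y:y^a\in\Delta\}$ is adapted to it, and a loop $\lambda$ acts on it by lifting $\lambda^a$ to $\mathcal E$. Write $\partial_J$ for the union of $\{t_1,\ldots,t_n\}$ and the faces $\bM^j$ with $j\in J$.

\begin{prop}\label{isolation}
Let $\bar a$ list the specialisations $\beta(t^a)$ for non-empty $a\subset J$. If $\bar b'\in\bM$ has the same type as $\bar b$ over $(t,\bar a)$, then it has the same type as $\bar b$ over $\partial_J$.
\end{prop}

\begin{proof}
By (\ref{criterion}), some loop $\lambda$ fixes $\bar a$, carries $\bar b$ to $\bar b'$ and satisfies the hypotheses of Lemma \ref{loops}. Given finitely many elements of the faces, choose the $\Delta_j$ adapted to them. The loop $\lambda'$ fixes these elements and carries $\bar b$ to $\bar b'$. Apply (\ref{criterion}) again.
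\end{proof}

\subsection{Arbitrary covers}

\begin{prop}\label{extension}
For $j\in J$, let $g_j$ be an automorphism of $\bM^j$ that fixes $t_i$ for all $i\neq j$. If the $g_j$ agree on the intersections of the faces, they extend to an automorphism of $\bM$ fixing $t$.
\end{prop}

\begin{proof}
We argue by induction on $|J|$, and write $J=J_0\cup\{i\}$. An automorphism fixing $t$ preserves each face. After composing with such an automorphism, we may therefore assume that $g_j$ is the identity for $j\in J_0$. Then $g_i$ fixes $\bM^i\cap\bM^j$ pointwise for these $j$. Let $f$ be the bijection of $\partial_J$ that is the identity on $\partial_{J_0}$ and equals $g_i$ on $\bM^i$.

We first show that $f$ preserves types. Let $\bar b$ be a tuple from the faces indexed by $J_0$, and let $\bar e$ be a tuple from $\bM^i$. For $\bar b$, choose an adapted hypersurface $\Delta$ that is a union of hypersurfaces $\pr_j^{-1}(\Delta_j)$. If a coordinate of $\bar b$ lies in $\bM^j$, the corresponding coordinate of $\beta(y)$ does not depend on $y_j$. Hence each coordinate of $\bar a:=\beta(t^{\{i\}})$ lies in some $\bM^i\cap\bM^j$, and $g_i$ fixes $\bar a$.

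Apply (\ref{criterion}) in $\bM^i$. It gives a loop $\lambda$ in $\CC^{n-1}$ that avoids the slice of $\Delta$ at $y_i=c_i$, fixes $\bar a$ and carries $\bar e$ to $g_i\bar e$. Form a loop in $\CC^n$ as follows: move $y_i$ from $t_i$ to $c_i$ inside $P$, follow $\lambda$ in the other coordinates, and move $y_i$ back. This loop fixes $\bar b$ and carries $\bar e$ to $g_i\bar e$. Thus $(t,\bar b,\bar e)\equiv(t,\bar b,g_i\bar e)$, as required.

We now extend $f$ by back-and-forth. Suppose that $f$, together with $\bar b\mapsto\bar b'$, preserves types, and let $e\in\bM$. Let $\bar a\subset\partial_J$ consist of $t$ and the tuple that Proposition \ref{isolation} attaches to $(\bar b,e)$. By Lemma \ref{step}, there is an $e'$ with
\begin{align*}
(\bar a,\bar b,e)\equiv(f\bar a,\bar b',e').
\end{align*}
Let $\bar a_1\supset\bar a$ be any finite tuple in $\partial_J$. By Lemma \ref{step}, there is an $e''$ with $(\bar a_1,\bar b,e'')\equiv(f\bar a_1,\bar b',e')$. Then $(\bar b,e'')$ has the type of $(\bar b,e)$ over $\bar a$, and hence over $\bar a_1$. So we may send $e$ to $e'$. The other direction is symmetric, and $\bM$ is countable.
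\end{proof}

\begin{prf}{Proof of Theorem \ref{covers}}
Let ${\bf N},{\bf N}'\in\cK$ have transcendence bases $(t_i)_{i\in I}$ and $(t'_i)_{i\in I}$ over $k$. For finite $s\subset I$, let ${\bf N}_s$ and ${\bf N}'_s$ be the restrictions to the algebraic closures of the corresponding subsets. By induction on $|s|$, we construct compatible isomorphisms $f_s:{\bf N}_s\rightarrow{\bf N}'_s$ with $f_s(t_i)=t'_i$.

By Lemma \ref{step} and back-and-forth, both ${\bf N}_s$ and ${\bf N}'_s$ are isomorphic to the structure $\bM$ of Section \ref{cubes}, with the given bases corresponding to $t$. The maps already constructed become compatible automorphisms of the faces. Proposition \ref{extension} provides $f_s$. The union of the $f_s$ is an isomorphism ${\bf N}\rightarrow{\bf N}'$.

An infinite transcendence degree is equal to the cardinality of the model, so this proves uniqueness. It also shows that every model is isomorphic to the substructure obtained by discarding one element of a basis. Hence every model has an extension with one more basis element. Starting from a countable model and taking unions of chains, we obtain models of all infinite cardinalities.
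\end{prf}

\subsection{Necessary conditions}

We return to Shimura varieties, with $k=\Qb$.

\begin{lem}\label{twist}
The map $\iota_\xi$ is admissible for every $\xi\in\cM(\AAA_f)$.
\end{lem}

\begin{proof}
We have $\pi\iota_\xi(x)=\pi\iota_\xi(y)$ if and only if $y=gx$ for a rational $g$ such that $g\varphi_x(\xi)g^{-1}\in g\varphi_x(\xi)K$. This says that $g\in K$, and hence that $g\in\Gamma$.

By Lemma \ref{tower}, $\iota_\xi(Y)\subset\hat Y$. Given $\bar y\in Y$, choose a rational $\mu$ with $\varphi_{\bar y}(\xi\mu)\in K^m$. Then $\bar x:=\varphi_{\bar y}(\mu)^{-1}\bar y$ lies in $Y$. By (\ref{rational}), $\iota_\xi(\bar x)=\iota_{\xi\mu}(\bar y)$, and this point lies over $p(\bar y)$.
\end{proof}

\begin{prop}\label{many}
If Condition \ref{OI} fails, the algebraic parts of the structures $\iota_\xi(X^+)$ fall into at least $2^{\aleph_0}$ classes under $\Gal(\Qb/k_0)$.
\end{prop}

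\begin{proof}
Suppose that there are fewer classes. Let $p(\bar x)$ be algebraic, with field of definition $L$ over $E$. Let $V\subset\cM_{\supp(\bar x)}(\AAA_f)$ be a compact open subgroup with $\varphi_{\bar x}(V)\subset K^m$. Each algebraic part is countable. Hence the points $\iota_v(\bar x)$, for $v\in V$, lie in fewer than $2^{\aleph_0}$ Galois orbits.

If $\sigma\iota_v(\bar x)=\iota_{v'}(\bar x)$, then $\sigma$ fixes $p(\bar x)$ and $r_{\bar x}(\sigma)=\varphi_{\bar x}(v'v^{-1})$. Therefore, the closed subgroup of $V$ that $\varphi_{\bar x}$ maps into the image of $r_{\bar x}$ has index less than $2^{\aleph_0}$. A closed subgroup of infinite index in a profinite group has index at least $2^{\aleph_0}$. So our subgroup is open, and Condition \ref{OI} holds.
\end{proof}

\subsection{Sufficient conditions}

Let $F$ and its faces be as in Section \ref{cubes}, with $n\geq1$. Let $F^\partial$ be the compositum of $\Qb(t)$ and all the faces, and put $\cA^\partial=\bigcup_j\cA(F^j)$. The next result needs no arithmetic hypothesis.

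\begin{prop}\label{crown}
Suppose that $p(\bar x)\in S(F)^m$, and let $B=\supp(\bar x)\setminus\cA^\partial$. There is an open subgroup $V\subset\cM_B(\AAA_f)$ such that, for every $v\in V$, some $\sigma\in\Gal(F/F^\partial)$ satisfies $\sigma\iota(\bar x)=\iota_v(\bar x)$.
\end{prop}

\begin{proof}
We apply Section \ref{cubes} to the covering $p:X^+\rightarrow S(\CC)$ and the tuple $\bar x$, with $J=\{1,\ldots,n\}$. Choose $\Delta$, $P$, $c$ and $\beta$, and let $\bar a$ list the specialisations. These choices do not depend on the level $K'$ used below.

The support of $\bar a$ lies in $\cA^\partial$, and so does $\cA(\Qb)$. Apply Lemma \ref{monodromy} to $(\bar x,\bar a)$, taking for $W$ the part of the locus of $(t,\bar x,\bar a)$ over the set where $y^a\notin\Delta$ for all $a\subset J$. We obtain a $V$ such that the closure of the monodromy group contains $(\varphi_{\bar x}(v),1)$ for all $v\in V$.

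Fix $v\in V$ and an open normal subgroup $K'\subset K$. There is a loop $\lambda$ carrying $(\bar x,\bar a)$ to $(\gamma\bar x,\gamma'\bar a)$, where $\gamma\equiv\varphi_{\bar x}(v)^{-1}$ and $\gamma'\equiv1$ modulo $K'$. Pull back $S^m_{K'}\rightarrow S^m$ to the locus of $(t,\bar x)$. This gives a finite covering of $\CC^n\setminus\Delta$, with a section induced by $\beta$. Since $\gamma'\equiv1$, the loop $\lambda$ satisfies the hypotheses of Lemma \ref{loops} for this covering.

Given a finite subset of the faces, we therefore obtain a loop $\lambda'$ that fixes this subset and has the same effect as $\lambda$ on the image of $\bar x$ in $S^m_{K'}$. Choose a finite Galois extension of $\Qb(t)$ in $F$ over which these data are defined, and move $\lambda'$ slightly so that it avoids the branch locus. Analytic continuation along $\lambda'$ is an automorphism of this extension. It fixes the given subset and, at level $K'$, sends $\iota(\bar x)$ to $\iota(\gamma\bar x)=[\bar x,\gamma^{-1}]$, which agrees with $\iota_v(\bar x)$ at this level. The result follows from the compactness of $\Gal(F/\Qb(t))$.
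\end{proof}

\begin{prop}\label{conjugate}
\begin{enumerate}
\item[(1)] Two Shimura structures on $F$ that agree on every face are conjugate under $\Gal(F/F^\partial)$.
\item[(2)] If Condition \ref{OI} holds, any two Shimura structures on $\Qb$ are conjugate under $\Gal(\Qb/k_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
We prove both statements together. In (2), put $\cA^\partial=\emptyset$ and use Lemma \ref{constants} in place of Proposition \ref{crown}. Let $\mathcal G$ be the Galois group in question, and let $D$ and $D'$ be the two structures.

We claim the following. Given a saturated tuple $\bar d$ in $D\cap D'$ and $e\in D$, there is a saturated tuple in $D$, containing $\bar d$ and $e$, that is mapped into $D'$ by some $\tau\in\mathcal G$ fixing $\bar d$.

Granting the claim, replace $D'$ by $\tau^{-1}D'$ and repeat, starting from the empty tuple and running through the countable set $D$. We obtain a sequence in $\mathcal G$ that is eventually constant on each point of $D$, with eventual value in the original $D'$. A cluster point $\sigma$ satisfies $\sigma D\subset D'$, and equality follows from $({\sf SF})$.

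To prove the claim, choose a frame in $D$ for each $\alpha\in\supp(e)\setminus\supp(\bar d)$. If $\alpha\in\cA^\partial$, the frame lies over a face. It is then contained in $D'$, and we add it to $\bar d$. Let $\bar e$ consist of $e$ and the remaining frames. Put
\begin{align*}
A=\supp(\bar d),\qquad B=\supp(\bar e)\setminus A.
\end{align*}
Then $\bar d$ and $(\bar d,\bar e)$ are saturated, and $B$ is disjoint from $\cA^\partial$.

Choose $\bar e'$ in $D'$ with $\pi(\bar e')=\pi(\bar e)$. By Lemma \ref{normal},
\begin{align*}
(\bar d,\bar e)=\iota_\xi(\bar x,\bar y),\qquad(\bar d,\bar e')=\iota_{\xi'}(\bar x',\bar y'),
\end{align*}
where $(\bar x',\bar y')$ is a translate of $(\bar x,\bar y)$. In particular, $\iota_{\xi'}(\bar y)$ lies in $D'$. Put $\zeta=\xi^{-1}\xi'$, with components $\zeta_A$ and $\zeta_B$. The equality $\iota_\xi(\bar x)=\iota_{\xi'}(\bar x')$ gives a rational $g$ such that $\bar x'=g\bar x$ and
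\begin{align*}
g\varphi_{\bar x}(\xi)=\varphi_{\bar x'}(\xi')=g\varphi_{\bar x}(\xi')g^{-1}.
\end{align*}
Hence $\varphi_{\bar x}(\zeta_A)=g$ is rational. Since $\bar x$ is saturated, (\ref{factor}) shows that $\varphi_{\bar y}(\zeta_A)$ is rational too. By (\ref{rational}), it follows that
\begin{align*}
\iota_{\xi\zeta_B\mu}(\bar y)\text{ lies in }D'\quad\text{for all }\mu\in\cM_B(\QQ).
\end{align*}

Apply Proposition \ref{crown} to $(\bar x,\bar y)$, and intersect the resulting subgroup with $\cM_B(\AAA_f)$ to obtain an open subgroup $V$. By strong approximation, we can choose $\mu$ so that $\xi\zeta_B\mu=v\xi$ with $v\in V$. Take $\tau\in\mathcal G$ with $\tau\iota(\bar x,\bar y)=\iota_v(\bar x,\bar y)$. The Galois action commutes with the right action of $G(\AAA_f)$, and so
\begin{align*}
\tau(\bar d,\bar e)=\iota_{v\xi}(\bar x,\bar y).
\end{align*}
Since $\varphi_{\bar x}(v)=1$, the element $\tau$ fixes $\bar d$. By the choice of $\mu$, it maps $\bar e$ into $D'$.
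\end{proof}

\begin{teo}\label{relative}
For any Shimura variety, two Shimura structures with the same algebraic part and the same transcendence degree are isomorphic over $\Qb$.
\end{teo}

\begin{proof}
We construct compatible isomorphisms $f_s$ over the finite subsets $s$ of a transcendence basis, as in the proof of Theorem \ref{covers}. We start with the identity on $\Qb$. At the inductive step, identify both fields with the field $F$ of Section \ref{cubes}. The maps already constructed become compatible automorphisms of the faces $F^j$.

By Proposition \ref{extension}, applied with $T$ a point and $\Gamma$ trivial, they extend to some $\sigma\in\Gal(F/\Qb(t))$. The image of the first structure under $\sigma$ agrees with the second on every face. By Proposition \ref{conjugate} (1), we obtain $f_s$ by composing $\sigma$ with an element of $\Gal(F/F^\partial)$.
\end{proof}

\begin{teo}\label{equiv}
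For any Shimura variety $S$, the following are equivalent:
\begin{enumerate}
\item[(1)] Condition \ref{OI} holds.
\item[(2)] $\Phi_S$ has exactly one model in every infinite cardinality.
\item[(3)] $\Phi_S$ has fewer than $2^{\aleph_0}$ models in some infinite cardinality.
\item[(4)] Every admissible map is standard.
\end{enumerate}
\end{teo}

\begin{proof}
By Theorem \ref{relative} and the chain argument in the proof of Theorem \ref{covers}, the algebraic part of each $\iota_\xi(X^+)$ occurs in a model of every infinite cardinality. If (1) holds, uniqueness follows from Proposition \ref{conjugate} (2) and Theorem \ref{relative}. Thus (1) implies (2). Clearly (2) implies (3), and it implies (4) by Lemma \ref{maps}. If (1) fails, then (3) and (4) fail by Lemma \ref{twist} and Proposition \ref{many}.
\end{proof}

Part (2) of Theorem \ref{main} is contained in Theorem \ref{equiv}. Part (1) follows from Theorem \ref{relative} and Lemma \ref{maps}.

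\section{Arithmetic}

\subsection{Condition \ref{OI} in abelian type}

Suppose that $(G,X)$ is the adjoint datum of a datum $(G_1,X_1)$ of Hodge type, and fix a symplectic embedding of the latter. A point $x\in X^+$ then determines an abelian variety $A_x$ up to isogeny. It can be defined over a number field when $p(x)$ is algebraic. On an open subgroup of the Galois group, $r_{\bar x}$ is the projection to $G^m$ of the representation on the adelic Tate module of $\prod_iA_{x_i}$ (see \cite{UY}).

The Mumford--Tate conjecture for an abelian variety $A$ over a number field asserts that the identity component $G_\ell$ of the Zariski closure of the $\ell$-adic Galois image equals $\MT(A)_{\QQ_\ell}$. Recall that $G_\ell$ is contained in $\MT(A)_{\QQ_\ell}$, by a theorem of Deligne, and that the Galois image contains an open subgroup of $G_\ell(\QQ_\ell)$, by a theorem of Bogomolov (see \cite{V}, \S1.1). We use three further results.
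\begin{enumerate}
\item[(a)] The groups $G_\ell$ and $\MT(A)_{\QQ_\ell}$ have the same connected centre (\cite{V}, Theorem 1.3.1).
\item[(b)] If the conjecture holds for two abelian varieties, it holds for their product (\cite{C}).
\item[(c)] On a Shimura variety of abelian type, suppose that the $\ell$-adic Galois image at a point is open in the $\ell$-adic image of the arithmetic fundamental group, for one prime $\ell$. Then the same is true for the adelic images (\cite{CK}, Theorem A).
\end{enumerate}

\begin{prf}{Proof of Theorem \ref{main} (3)}
Suppose that Condition \ref{OI} holds, and let $p(x)$ be algebraic. The map $\MT(A_x)\rightarrow\MT(x)$ is surjective with central kernel, and the image of $G_\ell$ contains $\MT(x)^{\der}_{\QQ_\ell}$. Hence $G_\ell$ contains $\MT(A_x)^{\der}_{\QQ_\ell}$, and the conjecture for $A_x$ follows from (a).

Conversely, suppose that the conjecture holds for all these abelian varieties, and let $p(\bar x)$ be algebraic. By (b), it holds for $A=\prod_iA_{x_i}$. Then (c) applies to the point defined by $A$ on the Shimura variety of $\MT(A)$. The adelic image of the fundamental group contains the closure of an arithmetic subgroup of $\MT(A)^{\der}$. The simply connected cover of $\MT(A)^{\der}$ is $\cM_{\supp(\bar x)}$. By strong approximation, the Galois image therefore contains the image of an open subgroup of $\cM_{\supp(\bar x)}(\AAA_f)$. Projecting to $G^m$ gives Condition \ref{OI}.
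\end{prf}

\subsection{Unconditional cases}

Vasiu proved the Mumford--Tate conjecture for $A$ when each $\QQ$-simple factor of the adjoint Shimura datum of $A$ belongs to a certain list (\cite{V}, Theorem 1.3.4 and Examples 1.3.5). The list includes the types $A_1$, $A_3$, $B_n$ and $D_n^\RR$, and every type $A_n$ that has a real factor ${\rm PU}(1,n)$.

\begin{prf}{Proof of Corollary \ref{families}}
Every abelian variety over $\Qb$ is isogenous to a principally polarised one. The first assertion therefore follows from Theorem \ref{main} (3) and Theorem \ref{equiv}.

The data in (a), (b) and (c) are of abelian type, and so are their products. It suffices to check that, for a point $x$ of one of these data and $\alpha\in\supp(x)$, the pair $(M_\alpha^{\ad},Y_\alpha)$ is on Vasiu's list.

In case (a), the group $M_\alpha$ maps non-trivially to a group of type $A_1$, and so it has type $A_1$. In case (b), the domain $Y_x$ is a totally geodesic complex submanifold of a ball. Hence it is a ball or a point, and $M_\alpha^{\ad}$ has a real factor ${\rm PU}(1,m)$.

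In case (c), the point $x$ defines a Hodge structure of K3 type. By a theorem of Zarhin \cite{Za}, its Hodge group is the restriction of scalars of a special orthogonal or a unitary group over a totally real field. This group is indefinite at no more than one real place, where it has signature $(2,m)$ or $(1,m)$ respectively. The resulting types are $A_1$, $A_3$, $B_n$, $D_n^\RR$, or $A_m$ with a real factor ${\rm PU}(1,m)$.
\end{prf}

\subsection{Reduction to a single level}

In \cite{DH} and \cite{E}, only the map to $S$ is given, and the higher levels are encoded by Hecke translates. Under a mild hypothesis, this amounts to the same thing.

\begin{prop}
Suppose that no $G_{\QQ_\ell}$ has an anisotropic simple factor. There is a compact open subgroup $K_0$ such that, if $K\subset K_0$, a point $d\in\hat S(\CC)$ is determined by the points $\pi(gd)$, for $g\in G(\QQ)^+$.
\end{prop}

\begin{proof}
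Write $G_\ell^+$ for the image in $G(\QQ_\ell)$ of the $\QQ_\ell$-points of the simply connected cover. By the simplicity theorem of Tits \cite{T} and the hypothesis, a compact subgroup of $G(\QQ_\ell)$ normalised by $G_\ell^+$ is trivial. Fix distinct primes $\ell$ and $\ell_0$, a compact symmetric generating set $\Theta$ of $G_\ell^+$, and a lattice in the Lie algebra of $G$. Let $K_0$ consist of the elements that preserve the lattice and are congruent to $1$ modulo $\ell_0^N$, where $N$ is large.

Suppose that $d$ and $d'$ give the same points $\pi(gd)$. For each $g$ in the closure $\mathcal H$ of $G(\QQ)^+$ in $G(\AAA_f)$, there is then a unique $\kappa(g)\in K$ with $d'g=dg\kappa(g)$. For $g,s\in\mathcal H$, the element
\begin{align*}
\theta=\kappa(g)\,s\,\kappa(gs)^{-1}s^{-1}
\end{align*}
fixes $dg$. It is therefore conjugate in $G(\AAA_f)$ to a rational element $\gamma$ that fixes a point of $X$. Such a $\gamma$ is semisimple, and its eigenvalues on the Lie algebra have absolute value $1$.

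By strong approximation, $\mathcal H$ contains $G_{\ell'}^+$ for every prime $\ell'$. Let $s\in\Theta$. The characteristic polynomial of $\gamma$ has bounded rational coefficients, with bounded denominators that are powers of $\ell$. It is congruent modulo $\ell_0^N$ to that of the identity. For large $N$ the two polynomials are equal, and so $\theta=1$. Hence $\kappa(gs)=s^{-1}\kappa(g)s$ for all $s\in G_\ell^+$. The conjugates of $\kappa(g)$ under $G_\ell^+$ thus remain in $K$, so the component of $\kappa(g)$ at $\ell$ is trivial, for every $g$.

For arbitrary $s\in\mathcal H$, the component of $\theta$ at $\ell$ is now trivial. Since $\gamma$ is rational, $\theta=1$. Hence all $\mathcal H$-conjugates of $\kappa(1)$ lie in $K$, and $\kappa(1)=1$.
\end{proof}

In this situation, let $q_0:X^+\rightarrow S(\CC)$ be a map whose fibres are the $\Gamma$-orbits, and such that $q_0(Y)=p(Y)$ for every special domain $Y$. Graphs of elements of $G(\QQ)^+$ and special points are special domains, so this includes the modularity and special points conditions of \cite{DH}.

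For $\bar x\in Y$, any finitely many of the equations $\pi(g\bar d)=q_0(g\bar x)$ have a common solution $\bar d\in\iota(Y)$. The fibres of $\pi$ are compact, so the whole system has a solution in $\hat Y(\CC)$. By the proposition, the solution is unique in $\hat S(\CC)^m$. Thus $q_0$ lifts to a unique admissible map, and conversely every admissible map arises in this way. Theorem \ref{main} therefore holds for such $S$ with $S(\CC)$ in place of $\hat S(\CC)$.

\end{document}
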